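\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Ac{\mathbb{A}}
\def\G{\mathbf{G}}
\def\V{\mathcal{V}}
\def\M{\mathcal{M}}
\def\B{\mathcal{B}}
\def\Hy{\mathcal{H}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fe{\mathfrak{e}}
\def\fn{\mathfrak{n}}
\def\Qb{\overline{\mathbb{Q}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}

\title{CHARACTER SUMS OVER FINITE FIELDS WITH INFINITELY MANY
ALGEBRAIC TRANSFORMATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent 2020 \textit{Mathematics Subject Classification}.
11T24, 14F30, 14G35, 33C20.

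\noindent \textit{Key words and phrases}.
Hypergeometric functions over finite fields, algebraic transformations,
correspondences, monodromy, $F$-isocrystals, Newton slopes.

\begin{abstract}
A special case of the quadratic ${}_2F_1$ transformation of Evans and Greene
can be iterated to give infinitely many transformations of one character sum.
We ask which families of character sums, of any rank and in any
characteristic, have this property. For families with simple monodromy, we show
that a $p$-adic invariant $\delta$ must equal $1$, and that this suffices for
families coming from abelian varieties. The monodromy must then have type $A$,
and in the presence of a cusp the family comes from elliptic curves. As
applications, we prove finiteness for hypergeometric functions of higher rank
when $p$ exceeds the common order of the characters, and we find a ${}_3F_2$
which has infinitely many transformations in characteristic $7$ but in no other
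characteristic $p\ge5$.
\end{abstract}

\section{Introduction}

Fix a power $q$ of a prime $p$, an algebraic closure $k$ of $\F_q$, and a prime
$\ell\ne p$. The Gauss sum of a multiplicative character $A$ is written $G(A)$.
For odd $p$, let $\phi$ be the quadratic character, and consider Greene's
hypergeometric function \cite{Greene}
\[
F(x)={}_2F_1(\phi,\phi;\varepsilon\mid x)
=\frac1q\sum_{y\in\F_q}\phi\bigl(y(y-1)(1-xy)\bigr),\quad x\ne0 .
\]
The quadratic transformation of Evans and Greene \cite[Theorem 2]{EG} contains
the identity
\begin{equation}\label{landen}
F\left(\frac{4x}{(1+x)^2}\right)=F(x^2),\quad x\ne0,-1.
\end{equation}
The same function occurs on both sides, so \eqref{landen} can be iterated.

Over the complex numbers, such infinite supplies of transformations are
explained by Margulis's commensurator criterion \cite{Mar}, \cite{Moc}: a
Fuchsian lattice with infinitely many self-correspondences is arithmetic. For
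triangle groups, arithmeticity is decided by Takeuchi's numerical test
\cite{Tak}. Over finite fields, many individual transformations are known
\cite{EG}, \cite{FLRST}, \cite{HT}, but there is no uniformization to which
Margulis's theorem could be applied. Our purpose is to give a numerical test in
characteristic $p$.

A family of character sums is the trace function of a sheaf. Throughout, $X$ is
a smooth geometrically connected curve over $\F_q$, and $\V$ is a pure lisse
$\Qb_\ell$-sheaf on $X$. The Lie algebra $\fg$ of its geometric monodromy group
is semisimple \cite{Del}, and \emph{we assume that $\fg$ is simple}. Nothing is
assumed about the rank or the ramification of $\V$, or about $p$. Let
$\Ad\V\subset\End\V$ be the subsheaf with fibre $\fg$.

A \emph{transformation} of $\V$ is an irreducible curve $C\subset(X\times X)_k$,
with dominant and separable projections $f$ and $g$, such that $f^*\Ad\V$ and
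$g^*\Ad\V$ become isomorphic over a finite extension of $k(C)$. (Separability is
imposed to discard the graphs of powers of Frobenius.) By Chebotarev's theorem,
the last condition holds whenever the trace function $t_\V$ satisfies a formula
\[
t_\V(f(x))=\rho(x)\,t_\V(g(x))
\]
over all finite extensions of a finite field, where $\rho$ is a trace function
of rank one, such as a product of Gauss sums and character values.

For a closed point $x$ with residue field of order $q_x$, let $P_x(T)$ be the
characteristic polynomial of Frobenius on $\Ad\V$. By \cite{Laf}, the
coefficients of the $P_x$ generate a number field $E$, and the roots are units
away from $p$, all of whose complex absolute values are $1$. Define
$\delta(\V)$ to be the least integer $\delta$ such that
\begin{equation}\label{delta}
q_x^{\delta}\,N_{E/\Q}P_x(T)\in\Z[T]\quad\text{for all }x.
\end{equation}
The \emph{slopes} at $x$, for a place of $E$ above $p$, are the valuations of the
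roots of $P_x$ divided by the valuation of $q_x$. They take the same
\emph{generic} values for all but finitely many $x$. We will see that
$\delta(\V)$ is the sum of the positive generic slopes over all embeddings
$E\to\Qb_p$. For the function $F$ above, $E=\Q$ and $\delta=1$.

Unless stated otherwise, $F$-isocrystals have coefficients in $\Q_p$ and are
taken with respect to the $p$-th power map. Their slope filtrations have the
smallest slope at the bottom. The \emph{degree} of an $F$-isocrystal is the sum
of its slopes, which is an integer. Our results are as follows.

\begin{lem}\label{key}
Let $L$ be a separable closure of $k(X)$, and let $\Gamma$ be a group of
$k$-automorphisms of $L$ under which every element of $L\setminus k$ has an
infinite orbit. Let $\fe$ be a Lie algebra in the category of $F$-isocrystals
over $L$, with an ideal $\fn\ne0$ whose slopes are negative. Suppose that
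\begin{itemize}
\item[\rm(i)] $\fe/\fn$ is the unit object, with a generator $\nu$ that acts as
$\lambda$ on the graded piece of $\fn$ of slope $\lambda$, for each $\lambda$;
\item[\rm(ii)] the extension $\fe/\fn'$ of $\fe/\fn$ by $\fn/\fn'$ is nonsplit
for each subobject $\fn'$ with $[\fn,\fn]\subset\fn'\subsetneq\fn$;
\item[\rm(iii)] $\gamma^*\fe\cong\fe$ as Lie algebra objects, for all
$\gamma\in\Gamma$.
\end{itemize}
Then $\fn$ is abelian of degree $-1$.
\end{lem}

Lemma \ref{key} takes the place of Margulis's theorem in the proof of our main
result.

\begin{thm}\label{main}
If $\V$ has infinitely many transformations, then $\delta(\V)=1$. If
$\delta(\V)=1$, then there are coprime positive integers $a,b$ and a place
$v\mid p$ of $E$ such that $\fg\cong\mathfrak{sl}_{a+b}$ and the nonzero generic
slopes of $\Ad\V$ at $v$ are
\begin{equation}\label{slope}
\pm\frac1{ab\,[E_v:\Q_p]},
\end{equation}
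each with multiplicity $ab$. At the other places above $p$, all slopes vanish.
\end{thm}

In particular, a family whose monodromy is not of type $A$ has only finitely many
transformations, in every characteristic. The next theorem is a converse. It
applies to sums attached to families of curves, and so to Greene's ${}_2F_1$.

\begin{thm}\label{converse}
Suppose that $\V$ is a direct summand of the first cohomology of an abelian
scheme over $X$. Then $\V$ has infinitely many transformations if and only if
$\delta(\V)=1$.
\end{thm}

When there is a cusp, no geometric hypothesis is needed, and all the
transformations can be described.

\begin{thm}\label{cusp}
Suppose that $\V$ has infinite local monodromy at some point at infinity of $X$.
Then $\V$ has infinitely many transformations if and only if, on a finite cover
of $X$, $\Ad\V$ is the adjoint sheaf of a nonisotrivial family of elliptic
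curves. On such a cover, the transformations are the components with separable
projections of the modular equations $\Phi_N(j(x),j(y))=0$, $N\ge1$.
\end{thm}

Now let $A_1,\dots,A_n,B_1,\dots,B_n$ be characters of $\F_q^*$ with
$A_i\ne B_j$ for all $i,j$. Katz's hypergeometric sheaf $\Hy$
\cite[Chapter 8]{ESDE} is lisse and pure of weight $2n-1$ away from
$0,1,\infty$. Its trace function, a normalization of ${}_nF_{n-1}$, satisfies
\begin{equation}\label{mellin}
\sum_{x\ne0}t_\Hy(x)\chi(x)=\pm\prod_{i=1}^nG(A_i\chi)\,G(\overline{B_i\chi}).
\end{equation}
If its monodromy is infinite and primitive, the identity component is $SL_n$,
$Sp_n$ or $SO_n$ \cite{BH}.

\begin{thm}\label{hyp}
Suppose that this identity component is $SL_n$ with $n\ge3$, $Sp_n$ with
$n\ge4$, or $SO_n$ with $n\ge5$. If the orders of all $A_i$ and $B_i$ divide an
integer $N<p$, then $\Hy$ has only finitely many transformations.
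\end{thm}

The condition on $N$ holds for all characters of the prime field $\F_p$. It
cannot be omitted. Let $p\ge5$, let $\chi_3$ be a cubic character of $\F_q^*$,
and put
\begin{equation}\label{S}
S(t)=-\sum_{x\in\F_q}\chi_3(x^4+x+t),\quad 256t^3\ne27 .
\end{equation}
This is the trace function of a sheaf of rank $3$. For $t\ne0$, orthogonality
gives
\[
-S(t)=\chi_3(t)+\frac{\chi_3(t)}{(q-1)G(\overline{\chi_3})}
\sum_A G(\overline A)\,G(A^4)\,G(\overline{\chi_3A^3})\,A^3(t).
\]
By the Hasse--Davenport product relation, when $q\equiv1\pmod{36}$ this is, up
to an elementary factor, the finite field version of
${}_3F_2\bigl(\frac1{36},\frac{13}{36},\frac{25}{36};\frac12,\frac34\mid
27/(256t^3)\bigr)$.

\begin{thm}\label{seven}
For every $p\ge5$, the sheaf of \eqref{S} has $\fg=\mathfrak{sl}_3$. It has
infinitely many transformations if and only if $p=7$.
\end{thm}

Thus a hypergeometric function over finite fields can have infinitely many
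transformations that belong to a single characteristic.

\medskip
\noindent
{\em Remark}:
The closest earlier work is that of Krishnamoorthy. In \cite{Kr1} he asks for a
Margulis theorem in characteristic $p$, studies invariant differential forms,
and points out that one-dimensional central leaves carry Hecke correspondences.
In \cite{Kr2} he recognizes Shimura curves from an invariant local system of
rank two, assuming that the curve is complete, the correspondence is \'etale,
$E=\Q$, and an associated $p$-divisible group is everywhere versal. The lattice
$\Lambda$ in Section 2 generalizes his generically versal lattice. The use of the
parabolicity theorem \cite{DA2} to study Hecke symmetry comes from the work of
D'Addezio and van Hoften \cite{DvH} on Shimura varieties of Hodge type. Descent
of crystals from the perfection follows Drinfeld \cite{Dr2}, and Section 4 runs
Chai's local stabilizer argument \cite{Chai} in reverse.

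We do not know whether the geometric hypothesis in Theorem \ref{converse} can be
removed. We expect every curve with $\delta=1$ to cover an open part of a
central leaf in a Shimura variety of type $A$, but we prove this only in the
setting of Theorem \ref{cusp}.

\section{Proof of Lemma 1}

Let $W$ be the Witt ring of $k$, and let $R\supset W$ be a Cohen ring of $L$. Lift
a separating element of $L$ to $t\in R$, let $\sigma$ be the Frobenius lift with
$\sigma(t)=t^p$, and put $\theta=t\,d/dt$. An $F$-isocrystal over $L$ is a vector
space over $R[1/p]$ with operators $\nabla=\nabla_\theta$ and $F$ satisfying
$\nabla F=pF\nabla$. Since $L$ is separably closed, an $F$-isocrystal with one
slope is \emph{constant}, that is, pulled back from $k$. Define Dwork's operator by
\[
\psi\Bigl(\sum_{i=0}^{p-1}\sigma(c_i)t^i\Bigr)=c_0 .
\]
We have $\theta(\sigma(c)t^i)=\sigma(ic+p\theta c)t^i$. Hence
$\psi\theta=p\theta\psi$, and $\theta$ is an isometric bijection of $\ker\psi$.

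Put $M=(\fe/[\fn,\fn])^\vee$ and $D=(\fn/[\fn,\fn])^\vee$, so that
\[
0\longrightarrow R[1/p]\longrightarrow M\longrightarrow D\longrightarrow0
\]
is exact. The action of $\nu$ splits the slope filtration of $D$. Thus
$D=D_0\otimes_WR$ for an $F$-isocrystal $D_0$ over $k$ with positive slopes. Let
$\widetilde\Gamma$ be the group of pairs consisting of $\gamma\in\Gamma$ and an
isomorphism as in (iii). Such isomorphisms preserve $\fn$ and $\nu$. We first
show that $\deg D_0=1$, and then that $\fn$ is abelian.

For a linear section $s:D\to M$, define maps $e,a:D\to R[1/p]$ by
\[
e=\nabla s-s\nabla,\qquad a=Fs-sF .
\]
Replacing $s$ by $s+b$ changes $\psi a$ into $\psi a+b-\psi bF$. The operator
$b\mapsto\psi bF$ is topologically nilpotent, because the slopes of $D$ are
positive. So there is a unique section with
\begin{equation}\label{normal}
\psi a=0,
\end{equation}
obtained by summing a geometric series. Fix this section. For $u\in D_0$, the
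relation $\nabla F=pF\nabla$ reads $e(Fu)+\theta a(u)=p\sigma(e(u))$. Writing
$V=pF^{-1}$ and applying $\psi$, we get
\begin{equation}\label{ea}
e(Vu)=\psi e(u),\qquad \theta a(u)=-(1-\sigma\psi)e(Fu).
\end{equation}
By \eqref{ea}, the kernel of $e$ on $D_0$ is a subobject over which $s$ splits
the extension. Conversely, a splitting over a subobject satisfies
\eqref{normal}, and so agrees with $s$. Therefore
\begin{equation}\label{inj}
\text{condition (ii) holds if and only if $e$ is injective on $D_0$.}
\end{equation}

It follows that
\[
\Lambda=\{u\in D_0:\ e(F^nu)\in R\text{ for all }n\ge0\}
\]
is a $W$-lattice. By \eqref{ea}, it is stable under $F$ and $V$, and
$M^\circ=R\oplus s(\Lambda\otimes R)$ is stable under $F$ and $\nabla$. Suppose
that $M'\subset M$ is any lattice stable under $F$ and $\nabla$, which meets
$R[1/p]$ in $R$ and has constant image $\Lambda'\otimes R$ in $D$. Starting the
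geometric series from a section with values in $M'$, we see that
$s(\Lambda')\subset M'$. Then $e(\Lambda')\subset R$, so $M'\subset M^\circ$. Thus
$M^\circ$ is the largest lattice of this kind. In particular it does not depend
on $t$, and it is preserved by $\widetilde\Gamma$.

Let $u\in V\Lambda$. By \eqref{ea}, $a(u)\in pR$, so the class of $s(u)$ in
$M^\circ/pM^\circ$ is killed by $F$. It is the only lift of $u$ with this
property. Applying the connection to it gives an intrinsic $k$-linear map
\[
\kappa:V\Lambda/p\Lambda\longrightarrow\Omega^1_{L/k},\qquad
\kappa(u)=e(u)\,dt/t \bmod p .
\]
If $\kappa(u)=0$, then $e(u/p)\in R$ and $F(u/p)\in\Lambda$, so
$u/p\in\Lambda$. Hence $\kappa$ is injective. Its source has dimension
$\dim_k\Lambda/F\Lambda=\deg D_0$. The group $\widetilde\Gamma$ acts on $\Lambda$
through the compact group $\Aut(\Lambda,F)$, so a subgroup of finite index fixes
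every $\kappa(u)$. The ratio of two such nonzero forms is an element of $L$ with
finite orbit, and so lies in $k$. This proves that $\deg D_0=1$.

Consequently $D_0$ is simple, of rank $h$ and slope $1/h$ for some $h$, and
$\Lambda$ is the contravariant Dieudonn\'e module of a one-dimensional formal group
$\B$ of height $h$ over $k$. The Dieudonn\'e functor is an antiequivalence over
$L$ \cite[Main Theorem 1]{dJ}, so $M^\circ$ comes from an extension of
$p$-divisible groups
\[
0\longrightarrow\B_L\longrightarrow Y\longrightarrow\Q_p/\Z_p\longrightarrow0 .
\]
Let $T_n\subset Y[p^n]$ be the fibre over $p^{-n}$. It is a torsor under
$\B[p^n]=\B[F^{nh}]$. We claim that it is reduced.

Its reduced subscheme is $\Spec L^{1/p^m}$ for some $m\le nh$. This is a torsor
under $\B[F^m]$, since $\B[F^{nh}]$ has only one closed subscheme of each length.
If $m<nh$, multiplication by $p^{n-1}$ shows that $T_1/\B[F^{h-1}]$ has an
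$L$-point. Let $Y'$ be the quotient of $Y/\B[F^{h-1}]$ by the group of order $p$
that this point generates. Multiplication by $p$ on $Y$ induces an isogeny
$Y'\to Y$ of degree $p$, which is an isomorphism on \'etale quotients. The
Dieudonn\'e crystal of $Y'$ contradicts the maximality of $M^\circ$, and the claim
follows.

Let $P$ be the perfect closure of $L$. The claim shows that
$\varprojlim T_n=\Spec P$. So $\Spec P$ is a torsor over $L$ under the
\emph{commutative} group scheme
\[
Z=\varprojlim\B[p^n]=\Spec O,\qquad O\cong k[y^{1/p^\infty}]/(y),
\]
and we obtain an isomorphism
\begin{equation}\label{groupoid}
P\otimes_LP\cong P\otimes_kO .
\end{equation}
It is equivariant for $\widetilde\Gamma$, which acts on $P$ through $\Gamma$ and on
$O$ through the profinite group $\Aut\B$.

Let $\Ac=A_{\rm cris}(O)$ be the universal $p$-adically complete divided power
thickening of $O$. It is the completed free $W$-module on the elements
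$[y^r]/\lfloor r\rfloor!$ with $0\le r\in\Z[1/p]$. Likewise
$A_{\rm cris}(P\otimes O)=W(P)\widehat\otimes\Ac$, and similarly with two factors
$O$. The ring $\Ac/p^n$ is generated by Teichm\"uller elements and their divided
powers, each of which depends only on one element of $O$. So every element of
$\Ac/p^n$ has open stabilizer in $\Aut\B$.

Write $\operatorname{gr}\fe=\fe_0\otimes_WR$, with
$\fe_0=\fn_0\oplus W[1/p]\nu$. Over $P$ the slope filtration splits uniquely, so
the value of $\fe$ on $W(P)$ is canonically $\fe_0\otimes_WW(P)$. Since $\fe$ is a
crystal over $L$, its two pullbacks to $A_{\rm cris}(P\otimes_LP)$ are identified.
By \eqref{groupoid}, this gives a Lie algebra automorphism $\beta$ of
$\fe_0\otimes_W(W(P)\widehat\otimes\Ac)$ which commutes with Frobenius. With $x$
denoting the variable on $\Spec P$ and $z,z'$ variables on $Z$, the cocycle
condition is
\begin{equation}\label{cocycle}
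\beta(x,z+z')=\beta(x,z)\,\beta(x+z,z').
\end{equation}
The graded pieces of $\fe$ are constant, so $\beta$ is the identity on them. By (i),
there is a unique $\mu\in\fn_0\otimes_W(W(P)\widehat\otimes\Ac)$ with
$\beta(\nu)=\exp(\ad\mu)\nu$. An automorphism fixing $\nu$ preserves the grading,
so $\beta=\exp(\ad\mu)$. The element $\mu$ is fixed by Frobenius and by
$\widetilde\Gamma$.

The part of $\fn_0$ of slope $-1/h$ is $D_0^\vee$, and it generates $\fn_0$. The
Lie subring generated by $\Lambda^\vee$ is therefore a lattice $\fn^\circ$, and an
element of $\widetilde\Gamma$ which is trivial on $\Lambda/p^n$ is trivial on
$\fn^\circ/p^n$. Multiply $\mu$ by a power of $p$ to make it integral. Modulo $p^n$,
it is then a finite sum $\sum b_i\otimes w_i$, where the $b_i$ belong to a basis of
$(\fn^\circ\otimes\Ac)/p^n$ over $W/p^n$, and $w_i\in W_n(P)$. A subgroup of finite
index in $\widetilde\Gamma$ fixes all these $b_i$, and hence all the $w_i$. The
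hypothesis on $\Gamma$ forces $w_i\in W_n(k)$. Thus $\mu\in\fn_0\otimes_W\Ac$; in
other words, $\beta$ does not depend on $x$.

Since $Z$ is commutative, \eqref{cocycle} now gives $[\mu(z),\mu(z')]=0$. Expand
$\mu=\sum\mu_r[y^r]/\lfloor r\rfloor!$ with $\mu_r\in\fn_0$. Then the $\mu_r$ commute
with each other. It remains to show that they generate $\fn_0$, or equivalently,
that they span $\fn_0/[\fn_0,\fn_0]$.

Their annihilator in $D_0$ is stable under $F$, so it is $0$ or $D_0$. Suppose that
it is $D_0$. Then $\beta$ acts trivially on $M$. Choose $u\in V\Lambda$ with
$\kappa(u)\ne0$, and let $\tilde u$ be its canonical lift over $W(P)$. This lift is
integral, since over a perfect field an $F$-crystal is the direct sum of a part on
which $F$ is bijective and a part on which $F$ is topologically nilpotent. Modulo
$p$ it is killed by $F$, so it is congruent to $s(u)$. The two pullbacks of
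$\tilde u$ to the torsion-free ring $A_{\rm cris}(P\otimes_LP)$ agree. Map this ring
to the square-zero thickening $(P\otimes_kP)/I^2$, where $I$ is generated by the
kernel of $L\otimes_kL\to L$. The difference of the two pullbacks of $s(u)$ is then
the image of $\kappa(u)$, which is nonzero by faithful flatness. This contradiction
shows that $\fn$ is abelian. Hence $\deg\fn=-\deg D_0=-1$, and Lemma 1 is proved.

\section{Proof of Theorem 2}

We use the following results for curves over finite fields. Two objects are called
\emph{companions} if their Frobenius polynomials correspond under an isomorphism of
fields of algebraic numbers.
\begin{itemize}
\item[(A)] An irreducible lisse sheaf with determinant of finite order has
irreducible companions, both $\ell$-adic and among overconvergent
$F$-isocrystals with coefficients in $\Qb_p$, for every embedding of its
trace field. Semisimple objects are determined by their Frobenius polynomials
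\cite{Laf}, \cite{Abe}.
\item[(B)] The monodromy groups of semisimple companions, arithmetic or geometric,
have the same component groups, and the same identity components with their
tautological representations \cite{Dr1}, \cite{DA1}.
\item[(C)] The Newton polygon of an $F$-isocrystal is constant on a dense open set
and lies on or above this polygon elsewhere. On that open set there is a slope
filtration \cite{KatzSF}.
\item[(D)] For an overconvergent $F$-isocrystal with constant slopes, the monodromy
group of the underlying convergent isocrystal is the stabilizer of the slope
filtration in the geometric monodromy group \cite[Theorem 1.1.1]{DA2}.
\end{itemize}

Let $\G$ be the adjoint group of $\fg$. Consider two objects whose arithmetic and
geometric monodromy groups lie between $\G$ and $\Aut\fg$, acting on $\fg$. Then
\begin{equation}\label{goursat}
\begin{gathered}
\text{either the two objects are isomorphic, or the geometric}\\
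\text{monodromy group of their sum contains $\G\times\G$.}
\end{gathered}
\end{equation}
Indeed, if the second alternative fails, Goursat's lemma shows that the identity
component is the graph of an automorphism of $\G$. The arithmetic monodromy group
normalizes it, and its normalizer in $\Aut\fg\times\Aut\fg$ is again a graph.

For $\tau:E\to\Qb_p$, let $M_\tau$ be the companion of $\Ad\V$. Like $\Ad\V$, it is
a quotient of its own exterior square, so by (B) its monodromy groups lie between
$\G$ and $\Aut\fg$. The $M_\tau$ are pairwise nonisomorphic, and by \eqref{goursat}
they remain so on finite covers. Hence $E$ is unchanged when $X$ is replaced by a
finite \'etale cover or a dense open subset. The generic slopes are also unchanged.
By (C), the integer $\delta(\V)$ of \eqref{delta} is the least integer not below
the sum of the positive generic slopes of all the $M_\tau$. So it is unchanged as
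well.

Let $K=k(X)$, with separable closure $L$. Let $\Gamma$ be the group of
$\gamma\in\Aut(L/k)$ such that the representation $\Ad\V$ of $\Gal(L/K)$ and its
conjugate by $\gamma$ are isomorphic on an open subgroup. The two embeddings of $K$
into $L$ given by $1$ and $\gamma$ define a curve in $(X\times X)_k$. This identifies
the transformations of $\V$ with the double cosets of $\Gal(L/K)$ in $\Gamma$. Each
double coset is a finite union of cosets. Thus there are infinitely many
transformations if and only if $\Gal(L/K)$ has infinite index in $\Gamma$, a
condition that is also insensitive to covers.

We may therefore assume that each $M_\tau$ has constant slopes, and has arithmetic
and geometric monodromy group $\G$. Choose a finite coefficient field for
$\bigoplus M_\tau$, and let $\M$ be the underlying $F$-isocrystal with coefficients
in $\Q_p$. By \eqref{goursat} and the Goursat--Ribet lemma, both of its monodromy
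groups become $\prod_\tau\G$ over $\Qb_p$. Their Lie algebra is a subobject
$\fh\subset\End\M$, with
\[
\fh\otimes\Qb_p\cong\bigoplus_\tau M_\tau .
\]
Let $\fn\subset\fh$ be the part with negative slopes. The slopes of $\fh$ are
symmetric about $0$, so
\begin{equation}\label{degree}
\delta(\V)=-\deg\fn .
\end{equation}
If $\fn$ were $0$, the roots of all $P_x$ would be roots of unity of bounded order,
by Kronecker's theorem. This is impossible, since the Frobenius elements are Zariski
dense in $\G$. So $\fn\ne0$.

The Lie algebra $\operatorname{gr}\fh$ is semisimple, since its fibres are isomorphic
to those of $\fh$. The derivation which is $\lambda$ in slope $\lambda$ is thus
$\ad\nu$ for a unique $\nu\in\operatorname{gr}_0\fh$. By uniqueness, $\nu$ is
horizontal and fixed by $F$. Let $\fe\subset\fh$ be the inverse image of the line
spanned by $\nu$. Then (i) of Lemma 1 holds.

To check (ii), shrink $X$ so that it is affine and has a unit $t$ which is an
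\'etale coordinate. Let $R_X\subset R$ be a $p$-adically complete lift of its
coordinate ring. The operators $\sigma,\theta,\psi$ preserve $R_X$. So the section
$s$ of \eqref{normal}, and the linear form $e$, are defined over $R_X[1/p]$. If (ii)
fails, then by \eqref{inj} the form $e$ kills a nonzero horizontal vector over
$R[1/p]$, and so do all the forms $\nabla^ne$. Their common kernel $D'$ over
$R_X[1/p]$ is then nonzero and stable under $\nabla$, and $s(D')$ is a convergent
subisocrystal of $M$ which meets the unit object in $0$. By (D), its fibre at a point
$x$ is stable under $\fn_x$. But $[\nu,\fn_x]=\fn_x$, so $\fn_x$ maps each vector of
$M_x$ outside the unit line onto that line. This contradiction proves (ii).

To check (iii), take $\gamma\in\Gamma$. There is a curve $C$ over a finite field,
with function field in $L$, and there are \'etale maps $f,g:C\to X$ representing $1$
and $\gamma$, such that $f^*\Ad\V$ and $g^*\Ad\V$ are geometrically isomorphic. They
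are then isomorphic by \eqref{goursat}, so $f^*\M\cong g^*\M$ by (A). Both pullbacks
still have monodromy group $\prod_\tau\G$. Hence $f^*\fh\cong g^*\fh$ as Lie algebra
objects, and (iii) follows.

Now suppose that there are infinitely many transformations. If some element of
$L\setminus k$ had a finite $\Gamma$-orbit, a symmetric function of the orbit would be
a nonconstant invariant $u\in K$. The index of $\Gal(L/K)$ in $\Gamma$ would then be
at most $[K:k(u)]$, which is finite. So Lemma 1 applies, and \eqref{degree} gives
$\delta(\V)=1$.

For the second assertion, assume only that $\delta(\V)=1$. Degrees are integers, so
$\fn$ is simple at each geometric point, of rank $h$ and slope $-1/h$ for some $h$.
Since Galois conjugation permutes the $M_\tau$ as it permutes the $\tau$, we have
$\End\fh=E\otimes\Q_p$. Thus $\fh=\bigoplus_{v\mid p}\fh_v$, and $\fn$ lies in a single
$\fh_v$. The fibre of $\fh_v$ at a $k$-point amounts to a form $\fg'$ of $\fg$ over
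the completed maximal unramified extension of $E_v$, with a semilinear automorphism
$\Phi$. Here $\Phi$ is the power of $F$ given by the residue degree of $E_v$. The slopes
give a grading $\fg'=\fg'_{-1}\oplus\fg'_0\oplus\fg'_1$. Normalize the valuation so that
a uniformizer has valuation $1$. Then $\Phi$ has valuation $-\deg\fn=1$ on the line
$\det\fg'_1$.

A grading with three terms is defined by a simple root having coefficient $1$ in the
highest root. Let $\varpi$ be the corresponding fundamental weight, and let $m$ be its
order modulo the root lattice. The characters of the Levi subgroup $H\subset\G$ are the
multiples of $m\varpi$. Write the character $\det\fg_1$ as $\iota\varpi$. The
automorphism group of the graded Lie algebra is the semidirect product of $H$ and a
group of diagram automorphisms fixing $\varpi$, so $m\varpi$ extends to it. Applying this
extended character to the form $\fg'$ gives a line with a semilinear action of $\Phi$.
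Its $(\iota/m)$-th power agrees with $\det\fg'_1$ up to a character of finite order.
The valuation of $\Phi$ on a line is an integer, so $\iota=m$. The possibilities are
as follows, where $a$ is the position of the root in type $A$.
\[
\begin{array}{c|cccccc}
 &A_{n-1}&B_n,\ n\ge2&C_n,\ n\ge3&D_n,\ n\ge4&E_6&E_7\\ \hline
\iota&n&2n-1&n+1&2n-2&12&18\\
m&n/\gcd(a,n)&1&\le2&\le4&3&2
\end{array}
\]
Hence $\fg=\mathfrak{sl}_n$ and $\gcd(a,n)=1$. With $b=n-a$ we have $\dim\fg_1=ab$, so
$h=ab[E_v:\Q_p]$. This gives \eqref{slope} and finishes the proof of Theorem 2.

\section{Proof of Theorem 3}

By Theorem 2, we need only construct transformations when $\delta(\V)=1$. Let $J$ be
the abelian scheme. After passing to a cover, we may assume that its arithmetic
monodromy group is connected. Replace $\V$ by an irreducible summand on which $\fg$
acts nontrivially, and replace $J$ by the simple isogeny factor that contains $\V$.
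By Tate's conjecture over function fields \cite[Chapter XII]{MB}, the isotypic parts of
the first cohomology of $J$ correspond to the embeddings of the center of
$\End(J)\otimes\Q$. So all its constituents are companions of $\V$. The overconvergent
$F$-isocrystal $\M_J$ of $J$ is semisimple \cite{Pal}, and its constituents are also
companions of $\V$. By (B), the Lie algebra of its geometric monodromy group is the
object $\fh$ of Section 3. Thus $\fn\subset\fe\subset\End\M_J$, and $\fn$ is abelian with
the single slope $-1/h$.

Enlarging $q$, choose $x\in X(\F_q)$ at which the slopes of $J$ are generic, and let $z$
be a local parameter there. Over $k[[z]]$, the graded pieces of $\M_J$ are constant, and
so is $\fn$. Write $M_x$ and $\fn_x$ for the fibres over $k$.

On each absolutely irreducible constituent of $\M_J$, the grading operator of the slope
filtration differs from $\nu$ by a scalar, by Schur's lemma. The eigenspaces of any lift
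of $\nu$ to $\fe$ therefore split the slope filtration of $\M_J$. These lifts form a
torsor under $\exp\fn$, and their splittings vary equivariantly. It follows that over
$k[[z]]$, the $F$-isocrystal $\M_J$ is the twist of the constant object $M_x$ by this
torsor, that is, by the extension $\fe$ of the unit object by $\fn_x$.

Let $\B$ be a one-dimensional formal group whose Dieudonn\'e module is a sufficiently
small lattice in $\fn_x^\vee$. By \cite[Main Theorem 1]{dJ}, $\fe^\vee$ comes from an
extension of $\Q_p/\Z_p$ by $\B$ over $k[[z]]$. As in Serre--Tate theory, such extensions
are classified by points
\[
\xi(z)\in\B(k[[z]])=zk[[z]] .
\]
We recall that homomorphisms of abelian schemes over $k[[z]]$ are the homomorphisms of
special fibres whose action on $p$-divisible groups lifts \cite{KatzST}. If $\xi=0$, this
would make $J$ isogenous to a constant abelian scheme, contrary to $\fg\ne0$. So
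$\xi\ne0$. After replacing $\B$ by a Frobenius twist, we may assume that $d\xi/dz\ne0$.

Let $\pi$ be the Frobenius endomorphism of $J_x$, and let $\mathbf T$ be the identity
component of the Zariski closure of $\pi^\Z$ in the $\Q$-torus $\Q[\pi]^*$. Since $\pi$
normalizes $\fn_x$, so does $\mathbf T(\Q_p)$. This gives an algebraic homomorphism from
$\mathbf T(\Q_p)$ to $(\End\B\otimes\Q)^*$. It is nontrivial, because the eigenvalues of
$\pi$ on $\fn_x$ are not units. As $\mathbf T$ is unirational, the closure of
$\mathbf T(\Q)$ in $\mathbf T(\Q_p)$ is open. Hence infinitely many elements
$\alpha\in\Aut\B$ come from quasi-isogenies in $\mathbf T(\Q)$.

For each such $\alpha$, use Weierstrass preparation to solve
\begin{equation}\label{branch}
\xi(z')=\alpha(\xi(z))
\end{equation}
with $z'$ in the maximal ideal of a finite separable extension $k[[w]]$ of $k[[z]]$.
Differentiating \eqref{branch} shows that both $dz$ and $dz'$ are nonzero. The elements
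$z$ and $z'$ define two maps $f,g:\Spec k[[w]]\to X$. By \eqref{branch}, the quasi-isogeny
that induces $\alpha$ carries the torsor defining one of $f^*\M_J$, $g^*\M_J$ to the torsor
defining the other. It therefore extends to an isomorphism between these
$F$-isocrystals. By \cite{dJ} and \cite{KatzST}, a multiple of it extends to an isogeny
between $f^*J$ and $g^*J$. This isogeny commutes with $\End J$, since its special fibre
lies in $\Q[\pi]$.

The image of $(f,g)$ is not dense in $X\times X$. Otherwise the two pullbacks of $J$ would
be isogenous over a finite extension of $k(X\times X)$, and the geometric monodromy of $J$
would be finite. The closure of the image is thus a curve $C_\alpha$, and its projections
are separable because $dz$ and $dz'$ are nonzero. The isogeny is defined over a finite
extension of $k(C_\alpha)$, and it respects the isotypic part containing $\V$. So
$C_\alpha$ is a transformation of $\V$.

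A nonzero endomorphism of $\B$ is injective on $\B(k[[w]])$. Hence distinct $\alpha$ give
distinct branches \eqref{branch} through $(x,x)$. A curve has only finitely many branches
at a point, so there are infinitely many $C_\alpha$, as required.

\section{Proof of Theorem 4}

We begin with an observation that will be used again in Section 6. Let $\mathcal F$ be a
geometrically irreducible, nonconstant lisse sheaf with algebraic Frobenius eigenvalues on
an affine curve. Suppose that for some $p$-adic valuation, all its slopes are at least
$\lambda$. Its $L$-function is the polynomial $\det(1-T\,\mathrm{Frob}\mid H^1_c)$, and the
Euler product shows that the reciprocal roots have slopes at least $\lambda$. The inertia
invariants at the points at infinity inject into $H^1_c$. Therefore
\begin{equation}\label{boundary}
\text{the slopes on the inertia invariants are at least }\lambda .
\end{equation}

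Suppose that $\V$ has infinitely many transformations, and infinite local monodromy at a
point which we may take to be rational. The logarithm of the unipotent part of the local
monodromy is a nonzero inertia invariant of $\Ad\V$, with Frobenius eigenvalue $q^{-1}$.
By \eqref{boundary} and (C), $\Ad\V$ has a generic slope $\le-1$ at every place of $E$ above
$p$. Theorem 2 now forces $a=b=1$ and $E=\Q$.

On a finite cover, the representation into $PGL_2(\Qb_\ell)$ lifts to $SL_2(\Qb_\ell)$,
giving a sheaf $\V_1$ of rank $2$. Since $E=\Q$, its finitely many conjugate companions all
have the same adjoint, so they are quadratic twists of $\V_1$. On a further cover, $\V_1$
has rational traces. Take $q$ to be a square and twist $\V_1$ to have weight $1$. It is then
irreducible, with rational traces, determinant $\Qb_\ell(-1)$, and infinite monodromy at a
cusp. By Drinfeld's theorem \cite[Proposition 19]{ST}, such a sheaf is the cohomology of a
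family of elliptic curves.

Conversely, a nonisotrivial family of elliptic curves has $\delta=1$, so Theorem 3 applies.
Along a transformation, the two adjoint sheaves are isomorphic over a finite field by
\eqref{goursat}, so the two Tate modules differ by a quadratic twist. By
\cite[Chapter XII]{MB}, the two elliptic curves are geometrically isogenous, which means that
their invariants satisfy a modular equation. Since an isogeny in turn identifies the Tate
modules, Theorem 4 follows.

\section{Proof of Theorem 5}

Suppose that $\Hy$ has infinitely many transformations. By Theorem 2, the group is $SL_n$
or $SO_6$, and in the latter case $\{a,b\}=\{1,3\}$. Fix an embedding $\Qb\to\Qb_p$, and let
$\lambda_-$ and $\lambda_+$ be the least and greatest generic slopes of $\Hy$. The field $E$
lies in the $N$-th cyclotomic field, so all its completions above $p$ have the same degree
$d$. In both cases Theorem 2 gives
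\begin{equation}\label{upper}
\lambda_+-\lambda_-\le\frac1{abd}\le\frac1{2d}.
\end{equation}

Work over an extension with $r=p^f$ elements, and let $\omega$ be its Teichm\"uller
character. Write the characters $A_i$, $B_i$, $\chi$ as $\omega^{-(r-1)u}$ with
$u=\alpha_i$, $\beta_i$, $y$, respectively, and assume that $Ny\notin\Z$. Put
\[
\Theta_j(u)=\sum_{i=1}^n\bigl(\{p^j\alpha_i+u\}+\{-p^j\beta_i-u\}\bigr),
\]
where braces denote fractional parts. By Stickelberger's theorem, the right side of
\eqref{mellin} has slope $f^{-1}\sum_{j=0}^{f-1}\Theta_j(p^jy)$. Each term on the left has
slope at least $\lambda_-$; for $x=1$, use \eqref{boundary}. The complex conjugate sheaf has
least slope $2n-1-\lambda_+$, and the same argument applies to it. Together these give
\begin{equation}\label{sandwich}
\lambda_-\le\frac1f\sum_{j=0}^{f-1}\Theta_j(p^jy)\le\lambda_++1 .
\end{equation}

The function $\Theta_j$ is constant on each of the $N$ open arcs into which the multiples of
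$1/N$ divide $\mathbb R/\Z$. Choose one such arc $I_j$ for each $j$. Since $p>N$, the set of
$y$ with $p^jy\in I_j$ for $0\le j\le f-2$ contains an interval of length $p^{2-f}/N$. It
therefore contains a multiple of $1/(r-1)$. Choose the arcs first to minimize and then to
maximize the $\Theta_j$, and let $f\to\infty$. By \eqref{sandwich},
\begin{equation}\label{lower}
\lambda_+-\lambda_-\ge\text{the mean value of }w_j,\qquad
w_j=\max\Theta_j-\min\Theta_j-1,
\end{equation}
where the extrema are taken over the arcs.

Each $w_j$ is a nonnegative integer, which vanishes exactly when the $p^j\alpha_i$ and the
$p^j\beta_i$ interlace. The monodromy is infinite, so by the interlacing criterion
\cite[Theorem 4.8]{BH}, \cite[Section 8.17]{ESDE}, we can choose the embedding so that
$w_0\ge1$.

Multiplying all parameters by $p^d$ conjugates $\Hy$ by an automorphism that fixes $E$. The
adjoint sheaf is therefore unchanged, and the new sheaf is geometrically a twist of $\Hy$ or
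of its dual by a tame sheaf of rank one. This twist is unramified at $1$, because both local
monodromies there are pseudoreflections and $n\ge3$. So it is a Kummer sheaf, and the new
parameters differ from the old by a translation and possibly a change of sign. Hence
$w_{j+d}=w_j$. Now \eqref{lower} gives $\lambda_+-\lambda_-\ge1/d$. This contradicts
\eqref{upper} and proves Theorem 5.

\section{Proof of Theorem 6}

Put $f=x^4+x+t$. The curve $y^3=f$ has genus $3$, and the sheaf $\V$ of \eqref{S} is one of
the two eigenspaces of the cube roots of unity on its first cohomology. The two eigenspaces
of regular differentials have bases $dx/y$ and $dx/y^2,\ x\,dx/y^2$.

Let $p=3m+1$. The $p$-divisible group of the Jacobian is then the product of a group of height
$3$ and dimension $1$ with its dual. For a suitable $p$-adic valuation, the slopes of $\V$ are
those of the first factor. They are $(0,0,1)$ if the Cartier operator is nonzero on $dx/y$.
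Otherwise they are $(\frac13,\frac13,\frac13)$ or $(0,\frac12,\frac12)$, according as the
Cartier operator on the other eigenspace is nilpotent or not. The Cartier operator on $dx/y$ is
given by the coefficient of $x^{p-1}$ in $f^m$, which is
\begin{equation}\label{hasse}
\sum_{2m/3\le i\le3m/4}\frac{m!}{i!\,(3m-4i)!\,(3i-2m)!}\ t^{3i-2m}.
\end{equation}

First let $p=7$. The sum \eqref{hasse} is empty. For $t\in\F_7$, the matrix of the Cartier
operator on the other eigenspace consists of the coefficients of $x^6,x^5,x^{13},x^{12}$ in
$f^4$, and equals
\[
\begin{pmatrix}12t&12t^2\\4&4t\end{pmatrix}.
\]
It is nilpotent for $t=0$ but not for $t=1$. So the slopes are $(\frac13,\frac13,\frac13)$ at
$t=0$, and they are $(0,\frac12,\frac12)$ at $t=1$ and generically.

The identity component of the geometric monodromy group is one of $1$, $SL_2$, $SO_3$, $SL_3$.
In the first two cases, $\V$ would have a geometrically constant subsheaf on a finite cover, and
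all fibres would share a slope. In the third case, the slopes of each fibre would be in
arithmetic progression. Hence it is $SL_3$. The singular points of the family are finite \'etale
over $\Z[1/6]$, so by (B) and tame specialization \cite[Section 8.17]{ESDE}, the same holds for
every $p\ge5$. The traces on $\Ad\V$ are $|S(t)|^2/q-1$, so $E=\Q$.

For $p=7$, the positive generic slopes of $\Ad\V$ are $\frac12,\frac12$. Thus $\delta(\V)=1$, and
Theorem 3 gives infinitely many transformations.

For $p=3m+1>7$, the sum \eqref{hasse} is not empty: take $i=3,4,7$ for $m=4,6,10$, and note that
the range has length at least $1$ when $m\ge12$. Its coefficients are prime to $p$. So the generic
slopes are $(0,0,1)$, and $\delta(\V)=2$.

Finally let $p\equiv2\pmod3$. Then $p$ is inert in $\Q(\sqrt{-3})$, so the three slopes of $\V$ are
symmetric about $\frac12$. They cannot take exactly two distinct values, as they would if
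$\delta(\V)=1$. In both of the last two cases Theorem 2 allows only finitely many transformations,
and the proof of Theorem 6 is finished.

\begin{thebibliography}{99}

\bibitem{Abe} T. Abe, Langlands correspondence for isocrystals and the existence of
crystalline companions for curves, J. Amer. Math. Soc. 31 (2018), 921--1057.

\bibitem{BH} F. Beukers and G. Heckman, Monodromy for the hypergeometric function
${}_nF_{n-1}$, Invent. Math. 95 (1989), 325--354.

\bibitem{Chai} C.-L. Chai, Every ordinary symplectic isogeny class in positive
characteristic is dense in the moduli, Invent. Math. 121 (1995), 439--479.

\bibitem{DA1} M. D'Addezio, The monodromy groups of lisse sheaves and overconvergent
$F$-isocrystals, Selecta Math. 26 (2020), Paper No. 45.

\bibitem{DA2} M. D'Addezio, Parabolicity conjecture of $F$-isocrystals, Ann. of Math. 198
(2023), 619--656.

\bibitem{DvH} M. D'Addezio and P. van Hoften, Hecke orbits on Shimura varieties of Hodge
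type, arXiv:2205.10344.

\bibitem{dJ} A. J. de Jong, Crystalline Dieudonn\'e module theory via formal and rigid
geometry, Publ. Math. IH\'ES 82 (1995), 5--96.

\bibitem{Del} P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{Dr1} V. Drinfeld, On the pro-semisimple completion of the fundamental group of a
smooth variety over a finite field, Adv. Math. 327 (2018), 708--788.

\bibitem{Dr2} V. Drinfeld, A stacky approach to crystals, arXiv:1810.11853.

\bibitem{EG} R. Evans and J. Greene, A quadratic hypergeometric ${}_2F_1$ transformation
over finite fields, arXiv:1511.00020.

\bibitem{FLRST} J. Fuselier, L. Long, R. Ramakrishna, H. Swisher, and F.-T. Tu,
Hypergeometric functions over finite fields, Mem. Amer. Math. Soc. 280 (2022), no. 1382.

\bibitem{Greene} J. Greene, Hypergeometric functions over finite fields, Trans. Amer. Math.
Soc. 301 (1987), 77--101.

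\bibitem{HT} J. W. Hoffman and F.-T. Tu, Transformations of hypergeometric motives,
arXiv:2003.05031.

\bibitem{KatzSF} N. M. Katz, Slope filtration of $F$-crystals, Ast\'erisque 63 (1979),
113--163.

\bibitem{KatzST} N. M. Katz, Serre--Tate local moduli, Lecture Notes in Math. 868,
Springer, 1981, 138--202.

\bibitem{ESDE} N. M. Katz, Exponential Sums and Differential Equations, Ann. of Math.
Stud. 124, Princeton, 1990.

\bibitem{Kr1} R. Krishnamoorthy, Correspondences without a core, Algebra Number Theory 12
(2018), 1173--1214.

\bibitem{Kr2} R. Krishnamoorthy, Rank 2 local systems, Barsotti--Tate groups, and Shimura
curves, Algebra Number Theory 16 (2022), 231--259.

\bibitem{Laf} L. Lafforgue, Chtoucas de Drinfeld et correspondance de Langlands, Invent.
Math. 147 (2002), 1--241.

\bibitem{Mar} G. A. Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer, 1991.

\bibitem{Moc} S. Mochizuki, Correspondences on hyperbolic curves, J. Pure Appl. Algebra 131
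(1998), 227--244.

\bibitem{MB} L. Moret-Bailly, Pinceaux de vari\'et\'es ab\'eliennes, Ast\'erisque 129 (1985).

\bibitem{Pal} A. P\'al, The $p$-adic monodromy group of abelian varieties over global
function fields of characteristic $p$, Doc. Math. 27 (2022), 1509--1579.

\bibitem{ST} A. Snowden and J. Tsimerman, Constructing elliptic curves from Galois
representations, arXiv:1708.02656.

\bibitem{Tak} K. Takeuchi, Arithmetic triangle groups, J. Math. Soc. Japan 29 (1977),
91--106.

\end{thebibliography}

\end{document}
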